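\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\tr}{^{\mathsf{T}}}
\newcommand{\sy}[1]{\mathsf{#1}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Cycles and Hilbert's Fourteenth Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{invariant theory, undecidability, infinite descent, reflection groups, first integrals}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a linear algebraic group has a non-constant invariant polynomial. This holds already for semidirect products of a torus and a vector group acting on one fixed vector space. It follows that finite generation of invariant rings, the property at issue in Hilbert's fourteenth problem, is undecidable, and that the known procedures for computing generators cannot be extended to all groups. The proof rests on a cycle, that is, a finite system of conditions which entails a copy of itself. We use this cycle to determine the degrees in which a certain graded algebra is non-zero, and we encode the halting problem in these degrees. Finally, we deduce that the existence of a polynomial first integral of a polynomial vector field is undecidable.
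\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an algebraic group acting linearly on a rational vector space $V$. Computational invariant theory aims at finding the ring $\Q[V]^G$ of polynomials that are constant on the orbits of $G$. Such polynomials also occur in verification, as the conserved quantities of loops with linear assignments, and in dynamics, as first integrals.

For reductive groups the ring is finitely generated, and generators can be computed \cite{Der99}. For other groups it need not be finitely generated, as Nagata showed in answer to Hilbert's fourteenth problem \cite{Nag59}. It is, however, always the ring of functions on a quasi-affine variety, see \cite{Win03}. This leaves three algorithmic tasks: to decide whether $\Q[V]^G$ is finitely generated, to find generators if it is, and to find the quasi-affine variety. Van den Essen \cite{Ess93} solved the second task for the additive group. Derksen and Kemper \cite{DK08} solved the second and the third for unipotent groups, and Kemper \cite{Kem16} treated further groups under additional hypotheses. The field of rational invariants is computable for every $G$ \cite{MQB99}. To the best of our knowledge, all three tasks have remained open for general $G$.

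We show that none of them has a solution. The reason is that one cannot even decide whether $\Q[V]^G=\Q$ (Theorem~\ref{thm:main}). In our examples $G=TU$, where $U$ is a fixed commutative unipotent group and only the torus $T$ depends on the input. Groups are given by a basis of their Lie algebra; for our groups defining equations can be computed from it. By extension of scalars the results hold over every field of characteristic zero.

Our argument has a parallel in the analysis of clause set cycles by Hetzl and Vierling \cite{HV20}. A cycle in their sense is a finite condition that entails a shifted copy of itself. Although only one step has to be checked, a cycle carries the force of an infinite descent, and they show that it can thereby establish a rate of growth which no term of the language attains. Our setting is commutative algebra. Our cycle is a finite system of divisibilities. Iterating it yields infinitely many elements of an algebra, and a descent shows that they account for all degrees of that algebra. The resulting invariants have degrees beyond every computable bound.

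The tools have several sources. The divisibilities are an instance of the Laurent phenomenon \cite{FZ02}, and our algebra is an upper bound in the sense of \cite{BFZ05}. Reflection groups were realized by transformations of this kind in \cite{TT09,IIO21,MOT23}, and Mukai \cite{Muk04} used reflection groups to produce counterexamples to Hilbert's problem. The geometry of reflection groups of indefinite signature is developed in \cite{DGK18}. Our rewriting of words is modeled on tag systems \cite{CM64}. The passage to linear groups is Nagata's construction, preceded by a reduction from binomial to linear conditions in the spirit of \cite{CT15}. We prove the versions that we need.

Section~\ref{sec:seeds} introduces the cycle and its algebra. In Section~\ref{sec:machines} we translate a register machine into a homomorphism of free groups, and in Section~\ref{sec:halting} we use this homomorphism to express halting in terms of degrees. Section~\ref{sec:groups} constructs the linear groups and proves the main results. Section~\ref{sec:case} applies them to vector fields and loops.

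\section{Seeds and Effective Matrices}\label{sec:seeds}

Let $\MM$ be the additive group of integer $2\times2$ matrices, with the unimodular symmetric form
\[
\pair XY=\det(X+Y)-\det X-\det Y .
\]
Multiplying both arguments by a matrix, on the left or on the right, multiplies the form by the determinant of that matrix. For real $p,q$ we write $[p,q]$ for the matrix $(p,1)\tr(q,1)$. Then
\begin{equation}\label{eq:pair}
\pair{[p,q]}{[p',q']}=(p-p')(q-q').
\end{equation}

\begin{defi}[System]
A system is a list $v_1,\dots,v_n\in\MM$ in which every index is declared mutable or frozen, subject to two conditions. The frozen vectors generate $\MM$. For mutable $i$ we have $\det v_i=1$, and $a_{ij}:=-\pair{v_i}{v_j}\ge1$ for all $j\ne i$. A matrix $Y\in\MM$ is dominant if $\pair{v_j}Y\le0$ for all $j$.
\end{defi}

For mutable $i$ the reflection $s_i(X)=X-\pair X{v_i}v_i$ is an isometry. Let $W$ be the group generated by these reflections. We also let $s_i$ act on $x\in\Z^n$, by replacing $x_i$ with $\sum_{j\ne i}a_{ij}x_j-x_i$. The map $x\mapsto\sum_jx_jv_j$ commutes with the two actions. The unit vectors of $\Z^n$ are denoted by $\mathbf 1_j$.

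Given elements $y_j,z_j$ of a ring, for $1\le j\le n$, and a mutable index $i$, we put
\[
P_i=\prod_{j<i}y_j^{a_{ij}}\prod_{j>i}z_j^{a_{ij}},\qquad
Q_i=\prod_{j<i}z_j^{a_{ij}}\prod_{j>i}y_j^{a_{ij}} .
\]

\begin{defi}[Seed, Flip]
Parameters are positive rationals $\lambda_i,\mu_i$, for mutable $i$, whose ratios $\mu_i/\lambda_i$ are multiplicatively independent. Let $R$ be a $\Q$-subalgebra of an ordered field. A seed in $R$ consists of $2n$ positive, pairwise comaximal elements $y_j,z_j\in R$ such that, for all mutable $i$,
\[
y_i\mid P_i+\lambda_iQ_i,\qquad z_i\mid P_i+\mu_iQ_i .
\]
The flip at a mutable index $i$ replaces $y_i$ and $z_i$ by
\[
y_i'=(P_i+\mu_iQ_i)/z_i,\qquad z_i'=(P_i+\lambda_iQ_i)/y_i .
\]
It also changes the parameters. With $\rho=\mu_i/\lambda_i$, it exchanges $\lambda_i$ and $\mu_i$, multiplies $\mu_j$ by $\rho^{a_{ij}}$ for $j>i$, and multiplies $\lambda_j$ by $\rho^{-a_{ij}}$ for $j<i$.
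\end{defi}

Flipping twice at $i$ restores the elements and the parameters. The next lemma says that being a seed is a cycle.

\begin{lem}\label{lem:flip}
The flip of a seed in $R$ is a seed in $R$ for the new parameters.
\end{lem}

\begin{proof}
The flip inverts the ratio $\rho$ and multiplies the other ratios by powers of $\rho$, so they remain independent. The new elements are positive and lie in $R$.

Let $\xi$ be $y_j$ or $z_j$, with $j\ne i$. One of $P_i,Q_i$ is divisible by $\xi$, and the other is a unit modulo $\xi$. Hence $y_i'$ and $z_i'$ are units modulo $\xi$. The ideal $(y_i',z_i')$ contains $P_i$ and $Q_i$, since $\lambda_i\ne\mu_i$, and is therefore the unit ideal. This proves comaximality.

The divisibilities at $i$ are immediate. Let $j\ne i$ be mutable and put
\[
\eta=\frac{y_i'/z_i'}{y_i/z_i}=\frac{P_i+\mu_iQ_i}{P_i+\lambda_iQ_i}.
\]
If $j>i$, the flip multiplies $P_j/Q_j$ by $\eta^{a_{ij}}$, and we have $\eta\equiv1$ modulo $y_j$ and $\eta\equiv\rho$ modulo $z_j$. If $j<i$, it multiplies $P_j/Q_j$ by $\eta^{-a_{ij}}$, and we have $\eta\equiv\rho$ modulo $y_j$ and $\eta\equiv1$ modulo $z_j$. In both cases the congruences $P_j/Q_j\equiv-\lambda_j \pmod{y_j}$ and $P_j/Q_j\equiv-\mu_j\pmod{z_j}$ turn into the corresponding congruences for the new parameters.
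\end{proof}

From now on the initial parameters are $\lambda_i=1$ and $\mu_i=$ the $i$-th prime. Let $y_j,z_j$ be indeterminates, and order $\Q(y,z)$ so that they are positive. For mutable $i$ put $F_{y_i}=P_i+\lambda_iQ_i$ and $F_{z_i}=P_i+\mu_iQ_i$.

\begin{defi}
For a variable $\xi$ let $L_\xi$ be the ring of Laurent polynomials over $\Q$ in the other variables. Let $R_\xi=L_\xi[\xi]$ if $\xi$ is frozen, and $R_\xi=L_\xi[\xi,F_\xi/\xi]$ if $\xi$ is mutable. The algebra of the system is $B=\bigcap_\xi R_\xi$, graded by $\deg y_j=\deg z_j=\mathbf 1_j$. A matrix $Y\in\MM$ is effective if $B_{e(Y)}\ne0$, where $e(Y)=(-\pair{v_j}Y)_j$.
\end{defi}

\begin{exa}
The construction of $B$ uses only the numbers $a_{ij}$. Take a mutable index $1$, a frozen index $2$, and $a_{12}=1$. Then $P_1=z_2$ and $Q_1=y_2$. The flip produces the elements $(z_2+2y_2)/z_1$ and $(z_2+y_2)/y_1$ of $B$. Their degree $(-1,1)$ is the linear form $x\mapsto(s_1x)_1$.
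\end{exa}

The example reflects a general pattern.

\begin{lem}\label{lem:degrees}
Let $w=s_{i_1}\cdots s_{i_l}$.
\begin{enumerate}
\item There are non-zero homogeneous $b_1,\dots,b_n\in B$ with $\deg(b_j)\cdot x=(wx)_j$ for all $x\in\Z^n$.
\item Let $f$ be frozen and $x=w\mathbf 1_f$. Then $x$ has no negative entry, and $e\cdot x\ge0$ whenever $B_e\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the indeterminates form a seed in every $R_\xi$, because all but one of them are units there. Flip at $i_l,\dots,i_1$, in this order. By Lemma~\ref{lem:flip} the resulting elements lie in every $R_\xi$. They are homogeneous, and each flip acts on their degrees by the formula for $s_i$.

For (2), start with the parameters obtained from the initial ones by flipping at $i_1,\dots,i_l$. Let $K=\Q(y,z)$, and order $K(\theta)$ by leading coefficients, where $\theta$ is a new indeterminate. Replacing $y_f$ by $\theta y_f$ and $z_f$ by $(\theta+1)z_f$, and keeping the other indeterminates, gives a seed in $K[\theta]$. Flip it at $i_l,\dots,i_1$. We obtain a seed in $K[\theta]$ for the initial parameters. Since leading coefficients are positive, its two $j$-th entries have degree $x_j$ in $\theta$. In particular $x_j\ge0$. The entries are algebraically independent over $\Q$, because flips are invertible.

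Let $b\in B_e$ be non-zero, and evaluate it at this seed. The value is non-zero. At a maximal ideal of $K[\theta]$ at most one entry $\xi$ is not a unit, so $b\in R_\xi$ shows that the value has no pole there. Hence the value is a polynomial. Every Laurent monomial of $b$ evaluates to a function of degree $e\cdot x$. Therefore $e\cdot x\ge0$.
\end{proof}

A descent now determines the effective matrices. They are the integer points of the Tits cone.

\begin{thm}\label{thm:tits}
For $Y\in\MM$ the following are equivalent.
\begin{enumerate}
\item $Y$ is effective.
\item $\pair{wv_f}Y\le0$ for all $w\in W$ and all frozen $f$.
\item $wY$ is dominant for some $w\in W$.
\end{enumerate}
Moreover, every $wv_f$ is a non-negative combination of $v_1,\dots,v_n$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:degrees}(2) gives the last statement and the implication from (1) to (2). Condition (2) is invariant under $W$. If it holds and $Y$ is not dominant, then $\pair{v_i}Y>0$ for a mutable $i$. Passing to $s_iY$ then strictly decreases the natural number $-\pair{v_f}Y$. This cannot go on forever, so (3) holds. Finally, if $wY$ is dominant, take the elements $b_j$ of Lemma~\ref{lem:degrees}(1). The product $\prod_jb_j^{-\pair{v_j}{wY}}$ lies in $B$ and has degree $e(Y)$.
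\end{proof}

\section{Register Machines and Free Groups}\label{sec:machines}

In Section~\ref{sec:halting} reflections will allow us to multiply a matrix simultaneously on the left and on the right. This section prepares a form of the halting problem that consists of such steps.

We fix a machine with finitely many states, among them distinct states $\sigma_0$ and $\sigma_h$, and with a modulus $\ell\ge2$. For each state $\sigma\ne\sigma_h$ and each $0\le r<\ell$ it has one instruction
\[
(\sigma,\ell u+r)\longrightarrow(\sigma',au+b)\qquad(u\in\N),
\]
where $\sigma'$ and $a,b\in\N$ depend on $\sigma$ and $r$. It halts on $N$ if the run from $(\sigma_0,N)$ reaches $\sigma_h$. A counter machine takes this form when its counters are stored as exponents of primes. By \cite[Chapter 14]{Min67} we can thus assume that the set of $N$ on which our machine halts is $\Sigma_1$-complete.

We first pass to words over a tick $\tau$ and the symbols $\sy H$ and $\sy A_\sigma,\sy B_\sigma,\sy E_\sigma,\sy F_\sigma$, for $\sigma\ne\sigma_h$. Put $\omega(\sigma,N)=(\sy A_\sigma\tau)^N\sy E_\sigma$ and $\omega(\sigma_h,N)=\sy H$. The level of a position in a word is the number of ticks to its left, modulo $\ell$. A symbol $X\ne\sy H$ at level $r$ has a production $\pi(r,X)$. With $\sigma',a,b$ taken from the instruction for $\sigma$ and $r$, the productions are
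\begin{align*}
\pi(r,\sy A_\sigma)&=\sy B_\sigma\ \text{ if }r=\ell-1,&
\pi(r,\sy E_\sigma)&=\sy F_\sigma\tau^{\ell-r},\\
\pi(r,\sy B_\sigma)&=(\sy A_{\sigma'}\tau)^a\ \text{ if }\sigma'\ne\sigma_h,&
\pi(r,\sy F_\sigma)&=\omega(\sigma',b),
\end{align*}
and they are empty in the remaining cases. Let $\omega$ be a word without $\sy H$ that ends at level $r$. Then $\Psi(\omega)$ is $\tau^r$ followed by the productions of the symbols of $\omega$, in order. We have
\[
\Psi(\omega(\sigma,\ell u+r))=\tau^r\,\sy B_\sigma^u\,\sy F_\sigma\,\tau^{\ell-r},\qquad
\Psi^2(\omega(\sigma,\ell u+r))=\omega(\sigma',au+b).
\]
So if the machine halts on $N$, the iterates of $\Psi$ on $\omega(\sigma_0,N)$ reach the word $\sy H$. Otherwise there are infinitely many iterates, each contains a symbol, and none contains $\sy H$.

Let $m=2\ell$. Let $F$ be the free group on the letters $t,\gamma,\delta$ and the following data letters: a letter $d$, and letters $X_0,\dots,X_{m-1}$ for each symbol $X$. The code $\overline\omega$ of a word $\omega$ is obtained by the substitution
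\[
\tau\mapsto t^2,\qquad X\mapsto X_0X_1\cdots X_{m-1}d^2 .
\]

\begin{defi}[Height, Active occurrence]
Consider a word in the letters of $F$ and their inverses, not necessarily reduced. The height of a position is the exponent sum of $t$ to its left, modulo $m$. An occurrence of a data letter or its inverse is active if its height is even. The word represents $\omega$ if it has the same final height as $\overline\omega$ and the same sequence of active occurrences, with the same signs and heights.
\end{defi}

Free reduction preserves the heights of the surviving letters. So if all active occurrences in a word are positive, none of them is ever cancelled.

The elements of final height $0$ form a subgroup with the Schreier basis
\[
\mathcal G=\{t^m\}\cup\{t^jxt^{-j}\mid 0\le j<m,\ x\ne t\text{ a letter}\}.
\]
A word of final height $e$, with $0\le e<m$, can be rewritten as $ft^e$, where $f$ is a word over $\mathcal G$. Here an occurrence of $x^{\pm1}$ at height $j$ contributes $(t^jxt^{-j})^{\pm1}$, and all other factors of $f$ are $t^{\pm m}$. Let $h=\sy H_0\in\mathcal G$, and let $\Gamma$ be the group generated by $\mathcal G\setminus\{h\}$.

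We define a homomorphism $\varphi:\Gamma\to F$. It depends on positive integers $k_g$, for $g\in\mathcal G$, which will be chosen in the next section. Put
\[
\varphi(t^m)=\gamma^{k_{t^m}}\delta^{-m}\gamma^{-k_{t^m}},\qquad
\varphi(g)=\gamma^{k_g}\,w_g\,x_g^{-1}\,w_g^{-1}\gamma^{-k_g}\quad(g\ne t^m).
\]
The word $w_g$ and the letter $x_g$ are as follows. For $X\ne\sy H$ and $0\le r<\ell$, choose $0\le j<m$ such that $-1-j$ is the final height of $\overline{\pi(r,X)}$, modulo $m$.
\begin{itemize}
\item For $g=t^{2r}X_0t^{-2r}$ let $w_g=\delta\,\overline{\pi(r,X)}\,\delta$ and $x_g=t$.
\item For $g=t^{2r}X_it^{-2r}$ with $1\le i\le j$ let $w_g=\delta$ and $x_g=t$.
\item For all other $g$ let $w_g$ be empty and $x_g=\delta$.
\end{itemize}

\begin{lem}\label{lem:step}
Let a word $c$ represent $\omega$, where $\omega$ does not contain $\sy H$, and rewrite $c$ as $ft^e$. Then $f\in\Gamma$, and the word $t^e\varphi(f)$ represents $\Psi(\omega)$. In $F$ it equals $f^{-1}c\,\varphi(f)$.
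\end{lem}

\begin{proof}
The generator $h$ does not occur in $f$. Factors of $f$ that do not come from active occurrences are mapped to words in $\gamma$ and $\delta$, and these letters are irrelevant for representation. Up to such letters, the code of a symbol $X$ at level $r$ contributes
\[
\overline{\pi(r,X)}\;t^{-1}\;\overline{\pi(r,X)}^{\,-1}\;t^{-j}.
\]
If this word starts at an even height, the data letters of its inverted part lie at odd heights. By the choice of $j$ it changes the height by the same amount as $\overline{\pi(r,X)}$. So it has the same active occurrences and the same final height as $\overline{\pi(r,X)}$. As $e$ is twice the final level of $\omega$, the claim follows.
\end{proof}

A syllable of a reduced word is a maximal power of one letter. Elements of $F$ converge to an infinite reduced word if their reduced forms eventually share any given prefix with it.

\begin{prop}\label{prop:words}
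Let $c=\overline{\omega(\sigma_0,N)}$.
\begin{enumerate}
\item If the machine halts on $N$, there is $g\in\Gamma$ such that the reduced form of $g^{-1}c\,\varphi(g)\gamma^{k_h}$ begins with $h$.
\item Otherwise there are $g_0,g_1,\ldots\in\Gamma$ such that $g_k$ and $c\,\varphi(g_k)$ converge to the same infinite reduced word. This word has infinitely many prefixes $ud^l$ in which $d^l$ is a syllable, $l\ge2$, and $ud^{l\pm1}t^{-j}\in\Gamma$ for some $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Starting from $c_0=c$, Lemma~\ref{lem:step} gives words $c_k=f_kt^{e_k}$ that represent the iterates of $\Psi$. With $g_k=f_0\cdots f_{k-1}$ we have $c_k=g_k^{-1}c\,\varphi(g_k)$ in $F$.

In case (1) some $c_k$ represents $\sy H$. Write $c_k=fhc'$, where $h$ is the first active occurrence. Then $f\in\Gamma$, and $\varphi(f)$ is a word in $\gamma$ and $\delta$. For $g=g_kf$ the element in question is $hc'\varphi(f)\gamma^{k_h}$. All active occurrences in this word are positive, so its first letter survives reduction.

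In case (2) consider the infinite word $c_0t^{-e_0}c_1t^{-e_1}\cdots$. Both $g_k$ and $c\,\varphi(g_k)=g_kc_k$ are given by prefixes of it. It has infinitely many active occurrences, all positive and none equal to $h$. Reducing the stretches between them gives the common limit. Every factor $X_{m-1}d^2$ of active occurrences survives and yields a syllable $d^l$ with $l\ge2$. For $j$ we take its height.
\end{proof}

\section{Effective Matrices and Halting}\label{sec:halting}

We will now construct two systems, independent of $N$. The first contains the homomorphism $\varphi$, and the second contains the identity of $F$.

Matrices act on the real projective line by fractional linear maps. Let $L=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let $D(a)=\{\zeta\mid|\zeta|\ge a\}\cup\{\infty\}$. Assign distinct positive multiples $o_x$ of $3$ to the letters $x$ of $F$, such that $o=o_\gamma$ is the largest. Put
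\[
u_x=\begin{pmatrix}o_x&-1\\1&0\end{pmatrix},\qquad D_x=u_x(D(1))=[o_x-1,o_x+1].
\]
We map $F$ to $\mathrm{SL}_2(\Z)$ by $x\mapsto u_xL^4u_x^{-1}$, and use the same notation for an element and its image. For $l\ne0$ we have
\begin{equation}\label{eq:ping}
x^l(\text{complement of }D_x)=u_x\bigl((4l-1,4l+1)\bigr)\subseteq D_x .
\end{equation}
Since $u_x(\zeta)=o_x-1/\zeta$, these intervals are disjoint and move to the right as $l\ge1$ increases.

\begin{lem}\label{lem:limit}
An infinite reduced word with infinitely many syllables determines an irrational number $p$ with the following property. If $g_k$ converges to the word and $z$ lies in no $D_x$, then $g_k(z)$ converges to $p$.
\end{lem}

\begin{proof}
At a finite point $u_x(\zeta)\notin D_x$ the derivative of $x^l$ is $\zeta^2/(\zeta+4l)^2\le1/9$. Let $u$ consist of the first $r$ syllables, and let $x$ be the letter of the next one. By \eqref{eq:ping} the intervals $u(D_x)$ are nested, and their lengths are at most $2\cdot9^{-r}$. Their common point $p$ has the stated property. A map in $\mathrm{SL}_2(\Z)$ with derivative at most $1/9$ at a rational point multiplies its denominator by at least $3$. If $p$ were rational, the points $u^{-1}(p)$ would therefore have an infinite descending sequence of denominators.
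\end{proof}

A box is a product $I\times J$ of compact real intervals. Its cone consists of the non-negative combinations of the matrices $[p,q]$ with $(p,q)\in I\times J$. A matrix of rank one in the cone is a positive multiple of such a $[p,q]$, as its second row and column show. Two boxes are opposed if one lies strictly to the left of and strictly above the other. By \eqref{eq:pair}, non-zero elements of the cones of opposed boxes have negative product.

\begin{lem}\label{lem:roots}
Let $u,v\in\mathrm{SL}_2(\Z)$ and let $a,b$ be positive integers. Suppose that $I=u(D(a))$ and $J=v(D(b))$ do not contain $\infty$. Then the cone of $I\times J$ contains $\alpha,\beta\in\MM$ of determinant $1$, with $\pair\alpha\beta=-2$, whose reflections satisfy
\[
s_\beta s_\alpha(X)=\bigl(uL^{2a+2b}u^{-1}\bigr)\,X\,\bigl(vL^{-2a-2b}v^{-1}\bigr)\tr .
\]
\end{lem}

\begin{proof}
Let $M=a+b$, $\alpha_0=\left(\begin{smallmatrix}M&1\\-1&0\end{smallmatrix}\right)$ and $\beta_0=\alpha_0\tr$. Their determinants are $1$ and $\pair{\alpha_0}{\beta_0}=-2$. For $\det\alpha=1$ we have $s_\alpha(X)=-\alpha\operatorname{adj}(X)\alpha$. Hence
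\[
s_{\beta_0}s_{\alpha_0}(X)=\beta_0\alpha_0^{-1}X\alpha_0^{-1}\beta_0=L^{2M}X(L^{-2M})\tr .
\]
The cone generated by the four matrices $(a,\pm1)\tr(b,\pm1)$ is defined by the four inequalities $(1,\pm a)X(1,\pm b)\tr\ge0$. It contains $\alpha_0$ and $\beta_0$. For a suitable sign, the isometry $X\mapsto\pm uXv\tr$ maps this cone onto the cone of $I\times J$. We take the images of $\alpha_0$ and $\beta_0$.
\end{proof}

We build the first system. For $g=t^jxt^{-j}\in\mathcal G$ take $u=t^ju_x$ and $a=1$. For $g=t^m$ take $u=u_tL^{2m-2}$ and $a=2m-1$. In both cases $g=uL^{2a+2}u^{-1}$, and we put $I_g=u(D(a))$. These intervals lie in $\bigcup_xD_x$ and are pairwise disjoint. Indeed, $u_t^{-1}$ maps the intervals $t^j(D_x)$ to disjoint subsets of $(4j-1,4j+1)$, and it maps $I_{t^m}$ to the complement of $(-1,4m-3)$. We now choose the numbers $k_g$ so that they strictly decrease as $I_g$ moves to the right.

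For $g\ne h$ take $b=1$ and $v=\gamma^{k_g}w_gu_{x_g}$, where $w_{t^m}$ is empty and $x_{t^m}=\delta$. Then $\varphi(g)=vL^{-2a-2}v^{-1}$. Put $J_g=v(D(1))$, and put $J_h=\{\gamma^{k_h}(0)\}$. By \eqref{eq:ping} every $J_g$ lies in $u_\gamma((4k_g-1,4k_g+1))$. So the boxes $I_g\times J_g$ are pairwise opposed. They are also opposed to the box $[0,1]\times[o+2,o+3]$.

The mutable vectors of the system $S$ are the pairs $\alpha,\beta$ that Lemma~\ref{lem:roots} provides for $g\in\mathcal G\setminus\{h\}$. Its frozen vectors are the four matrices $[p,q]$ given by the corners of $[0,1]\times[o+2,o+3]$; they form a basis of $\MM$. This is a system, the frozen vector $[0,o+3]$ is dominant, and the group of $S$ contains the maps
\[
\widehat g(X)=gX\varphi(g)\tr\qquad(g\in\Gamma).
\]
All vectors of $S$ lie in the cone of the box $\Omega=[0,o+1]\times[o-1,o+3]$.

For the second system let $\kappa=\operatorname{diag}(-1,1)$. For each letter $x$ apply Lemma~\ref{lem:roots} with $u=u_x$, $v=\kappa u_x\kappa$ and $a=b=1$. The corresponding boxes $D_x\times(-D_x)$ and the box $[0,1]\times[-1,0]$ are pairwise opposed. The resulting pairs are the mutable vectors of $S'$, and the corners of the last box give its frozen vectors. The frozen vector $[0,0]$ is dominant. The group of $S'$ contains the maps $X\kappa\mapsto gXg\tr\kappa$ for $g\in F$. In particular, with $\mathbf e=(0,1)\tr$, the orbit of $[0,0]$ contains
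\begin{equation}\label{eq:orbit}
\mathbf q\,\mathbf q\tr\kappa\qquad\text{for all }\mathbf q\in F\mathbf e .
\end{equation}

It remains to bring in the input. Let $c=\overline{\omega(\sigma_0,N)}$. This word is reduced and ends with $d$, so $c^{-1}(\infty)\in D_d$. Hence one of the two matrices $C=\pm c$ satisfies
\begin{equation}\label{eq:sign}
C_{21}q+C_{22}>0\qquad\text{for all }q\in[o-1,o+3].
\end{equation}
We call $Y\in\MM$ a witness for $N$ if $Y\ne0$, $Y$ is effective for $S$, and $C^{-1}Y\kappa$ is effective for $S'$. If $\mathbf q$ is a multiple of $(q,1)\tr$ and $c(q)$ is finite, then
\begin{equation}\label{eq:rankone}
C\mathbf q\,\mathbf q\tr=\mathbf q_2^2\,(C_{21}q+C_{22})\,[c(q),q].
\end{equation}

\begin{prop}\label{prop:halt}
If the machine halts on $N$, then there is a witness for $N$.
\end{prop}

\begin{proof}
Take $g$ from Proposition~\ref{prop:words}(1), and put $\mathbf q=\varphi(g)\gamma^{k_h}\mathbf e$ and $Y=C\mathbf q\,\mathbf q\tr$. By \eqref{eq:orbit} and Theorem~\ref{thm:tits}, $C^{-1}Y\kappa$ is effective for $S'$. Further,
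\[
\widehat g^{\,-1}(Y)=\pm\bigl(g^{-1}c\,\varphi(g)\gamma^{k_h}\mathbf e\bigr)\bigl(\gamma^{k_h}\mathbf e\bigr)\tr .
\]
By \eqref{eq:ping} this is a non-zero multiple of some $[p,q]$ with $(p,q)\in I_h\times J_h$. Let $Y_0=\pm\widehat g^{\,-1}(Y)$ be the positive multiple. It has negative product with every vector of $S$, so it is dominant.

We have to show that $\widehat g(Y_0)$ is $Y$ and not $-Y$. Adding $Y_0$ to $S$ as a frozen vector gives a system with the same group. By the last statement of Theorem~\ref{thm:tits}, $\widehat g(Y_0)$ lies in the cone of $\Omega$. So its lower right entry is positive, and $\mathbf q$ represents a point of $[o-1,o+3]$. By \eqref{eq:sign} and \eqref{eq:rankone} the lower right entry of $Y$ is positive too. Thus $Y=\widehat g(Y_0)$ is effective for $S$.
\end{proof}

The converse rests on a simple picture. The orbit in $S$ lies on a decreasing curve, and the orbit in $S'$ gives points on the increasing graph of $c$. An infinite run makes the two meet in an irrational point, and this point determines any witness up to a factor.

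\begin{prop}\label{prop:nonhalt}
If the machine does not halt on $N$, then there is no witness for $N$.
\end{prop}

\begin{proof}
Suppose that $Y$ is a witness. Then $f(p,q)=\pair{[p,q]}Y$ is a non-zero polynomial with integer coefficients, of degree at most one in each variable.

Let $\Lambda$ be the closure of the set of points $(g(0),\varphi(g)(o+3))$ with $g\in\Gamma$. Apply Theorem~\ref{thm:tits} to the dominant frozen vector $[0,o+3]$. Its images under the maps $\widehat g$ lie in the cone of $\Omega$, so they are positive multiples of the matrices of these points. They have non-positive product with $Y$ and with each other. Hence $\Lambda\subseteq\Omega$ and
\begin{equation}\label{eq:lambda}
f(p,q)\le0,\qquad(p-p')(q-q')\le0\qquad\text{for }(p,q),(p',q')\in\Lambda .
\end{equation}
For $S'$, the same theorem and \eqref{eq:orbit} give $\pair{C\mathbf q\,\mathbf q\tr}Y\ge0$ for all $\mathbf q\in F\mathbf e$.

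Take the infinite word of Proposition~\ref{prop:words}(2), and let $p_*$ be the irrational number that it determines. Then $g_k(0)\to p_*$ and $c\,\varphi(g_k)(o+3)\to p_*$. So the point $(p_*,q_*)$ with $q_*=c^{-1}(p_*)$ belongs to $\Lambda$.

For a prefix $ud^l$ as in that proposition, consider the two points $ud^{l\pm1}t^{-j}(0)$. Both lie in $u(D_d)$, and by \eqref{eq:ping} they lie strictly on different sides of $p_*$. Therefore $p_*$ is a limit, from the left and from the right, of points $g(0)$ with $g\in\Gamma$. For such a point $p$ close to $p_*$, take $\mathbf q=c^{-1}g\mathbf e$. Then \eqref{eq:sign} and \eqref{eq:rankone} give
\[
f(p,c^{-1}(p))\ge0 .
\]
Together with \eqref{eq:lambda} this shows that $p\mapsto f(p,c^{-1}(p))$ vanishes at $p_*$, and that its derivative vanishes there as well. Let $\nu>0$ be the derivative of $c^{-1}$ at $p_*$, and write $\Delta p=p-p_*$ and $\Delta q=q-q_*$. It follows that
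\[
f(p,q)=A\,(\Delta q-\nu\,\Delta p)+A'\,\Delta p\,\Delta q
\]
for some real numbers $A,A'$.

On $\Lambda$ we have $\Delta p\,\Delta q\le0$. So for $\Delta p\ne0$ the factor $\Delta q-\nu\Delta p$ has the sign of $-\Delta p$, and its absolute value is $|\Delta q|+\nu|\Delta p|$. If $A\ne0$, the first summand of $f$ dominates the second as $\Delta p\to0$. Since $\Lambda$ contains points with arbitrarily small $\Delta p$ of either sign, $f$ would be positive somewhere on $\Lambda$. Hence $A=0$ and $f=A'(p-p_*)(q-q_*)$ with $A'\ne0$. The coefficients $A'$ and $-A'p_*$ are integers, which contradicts the irrationality of $p_*$.
\end{proof}

\section{Effective Matrices and Linear Groups}\label{sec:groups}

In this section we turn witnesses into invariant polynomials. We first describe the algebra of a system by orders of vanishing, then make the loci of vanishing linear, and finally apply Nagata's construction.

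Let $\xi$ be a variable with mutable index $i$, and let $\mathbf a_\xi$ be the exponent vector of $P_i/Q_i$. The numbers $a_{ij}$ have greatest common divisor $1$, because the form is unimodular, $v_i$ is primitive and the frozen vectors generate $\MM$. So $\mathbf a_\xi$ is primitive. Let $C_\xi$ be the set of complex points at which $\xi=F_\xi=0$ and all other coordinates are non-zero. It is smooth and irreducible. The order of a polynomial along $C_\xi$ is its multiplicity at a general point of $C_\xi$. This order is at least $E$ if and only if, for all $k<E$, the coefficient of $\xi^k$ is divisible by $F_\xi^{E-k}$ in $L_\xi$.

\begin{lem}\label{lem:poly}
Fix a frozen index $f$. Let $e\in\Z^n$ and $E=e_f$. Multiplication by $\prod_{i\text{ mutable}}(y_iz_i)^E$ maps $B_e$ bijectively to the polynomials of degree $e+2E\sum_{i\text{ mutable}}\mathbf 1_i$ that have order at least $E$ along every $C_\xi$. In particular $B_0=\Q$.
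\end{lem}

\begin{proof}
A Laurent polynomial lies in $B$ if and only if two conditions hold. No frozen variable has a negative exponent, and for mutable $\xi$ and $k>0$ the coefficient of $\xi^{-k}$ is divisible by $F_\xi^k$ in $L_\xi$. The binomial $F_\xi$ has positive degree in the pair $y_f,z_f$ and is divisible by neither of them. So in an element of $B_e$ the coefficient of $\xi^{-k}$ vanishes for $k>E$. The product is thus a polynomial, and the divisibilities become the conditions on orders.
\end{proof}

We now take the variables of $S$ and $S'$ together and number their indices $1,\dots,n$. For $\varepsilon\in\Z^n$ and a family $E=(E_\xi)$ of integers, let $\mathcal P(\varepsilon,E)$ be the space of polynomials of degree $\varepsilon$ with order at least $E_\xi$ along each $C_\xi$. Let $B'$ and $e'$ belong to $S'$. By Lemma~\ref{lem:poly} we can compute from $N$ an injective linear map $Y\mapsto(\varepsilon(Y),E(Y))$ on rational matrices such that
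\begin{equation}\label{eq:tensor}
\mathcal P(\varepsilon(Y),E(Y))\cong B_{e(Y)}\otimes B'_{e'(C^{-1}Y\kappa)}\qquad(Y\in\MM).
\end{equation}
Its value is integral exactly for $Y\in\MM$, since the frozen entries of $e(Y)$ occur in $\varepsilon(Y)$.

For a polynomial $H$ on $\Q^M$ and a linear subspace $Z$, let $\deg_ZH$ be the largest degree of a restriction of $H$ to a translate of $Z$. If $H$ is a form of degree $D$, then $D-\deg_ZH$ is its order along $Z$. Given subspaces $Z_0=\Q^M,Z_1,\dots,Z_k$, let $\mathcal R(D,m_0,\dots,m_k)$ be the space of forms of degree $D$ with $\deg_{Z_j}H\le m_j$ for all $j$.

\begin{lem}\label{lem:linear}
There are such subspaces and an injective linear map $\Theta$ with the following properties. The vector $\Theta(\varepsilon,E)$ is integral if and only if $(\varepsilon,E)$ is, and in this case $\mathcal R(\Theta(\varepsilon,E))\cong\mathcal P(\varepsilon,E)$.
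\end{lem}

\begin{proof}
We consider linear forms with coefficients in $\N$ on the space $\Z^{2n}$ of exponent vectors. For such a form $\psi$, let $\psi^*$ arise by exchanging the exponents of $y_j$ and $z_j$ for all $j$. Each $\mathbf a_\xi$ has entries of both signs, so its annihilator is spanned by forms of this kind. Choose a finite set $\Phi$ of forms that is closed under ${}^*$ and contains such a spanning set for each $\xi$. Let $K\ge1$ bound their coefficients. Let $\psi_1,\dots,\psi_M$ list the members of $\Phi$ and, in addition, $K$ copies of each coordinate form. We introduce variables $x_1,\dots,x_M$ and the monomial map $\vartheta$ that pulls back the monomial with exponent vector $\alpha$ to $\prod_\nu x_\nu^{\psi_\nu(\alpha)}$.

Call $J\subseteq\{1,\dots,M\}$ balanced if $\sum_{\nu\in J}\psi_\nu$ is invariant under ${}^*$. On monomials of degree $\varepsilon$ this sum then has a constant value $m_J(\varepsilon)$, which is linear in $\varepsilon$. The full set is balanced, and so is the complement of a balanced set. Let $D$ be the value for the full set. For each balanced $J$ we include the coordinate subspace spanned by $J$, with the bound $m_J(\varepsilon)$.

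A form of degree $D$ satisfies these bounds if and only if each of its monomials has degree exactly $m_J(\varepsilon)$ in every balanced $J$. We claim that these monomials are the pullbacks of the monomials of degree $\varepsilon$. A copy of the coordinate of $y_j$ and a copy of the coordinate of $z_j$ form a balanced pair. So all copies of one coordinate have the same exponent, and these exponents form a vector $\alpha$ of degree $\varepsilon$. A form $\psi\in\Phi$, together with copies of coordinates that add up to $\psi^*$, is balanced as well. This forces its exponent to be $\psi(\alpha)$ and proves the claim. Thus the forms in question are the polynomials $P\circ\vartheta$ with $P$ of degree $\varepsilon$.

Now let $\xi$ be mutable, with $F_\xi=P_i+\lambda Q_i$, and let $J_\xi=\{\nu\mid\psi_\nu(\mathbf a_\xi)\ne0\}$. The integers $\psi_\nu(\mathbf a_\xi)$ have sum $0$ and greatest common divisor $1$. Choose non-zero rationals $c_\nu$, for $\nu\in J_\xi$, with $\prod_\nu c_\nu^{\psi_\nu(\mathbf a_\xi)}=-\lambda$. Let $Z_\xi$ be the subspace on which the first copy of the coordinate of $\xi$ vanishes and $(x_\nu)_{\nu\in J_\xi}$ is proportional to $(c_\nu)$.

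Consider the complex points of $Z_\xi$ with no further zero coordinate. The map $\vartheta$ sends them into $C_\xi$. It is a submersion at these points, as differentiation by the first copies shows. It also sends them onto $C_\xi$. Indeed, rescaling the $x_\nu$ with $\nu\notin J_\xi$ moves the image by the torus generated by the corresponding $\psi_\nu$. This torus is the kernel of the primitive character $\mathbf a_\xi$, and it is transitive on $C_\xi$. Submersions preserve multiplicities, so the order of $P\circ\vartheta$ along $Z_\xi$ is the order of $P$ along $C_\xi$. We include $Z_\xi$ with the bound $D-E_\xi$.

Let $\Theta(\varepsilon,E)$ consist of $D$ and all the bounds. Its entries are integer linear forms, and they include $\varepsilon_j$ and $D-E_\xi$. This gives the remaining assertions.
\end{proof}

With these subspaces let $V=\bigoplus_{j=0}^k(\Q\oplus Z_j)$, and write its points as $(t_j,\mathbf z_j)_j$. The vector group
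\[
U=\Bigl\{(\zeta_j)\in\prod_jZ_j\Bigm|\sum_j\zeta_j=0\Bigr\}
\]
acts linearly by $(t_j,\mathbf z_j)\mapsto(t_j,\mathbf z_j+t_j\zeta_j)$. The torus $\TT=\mathbb G_m^{k+2}$, with coordinates $r,r_0,\dots,r_k$, acts by $(t_j,\mathbf z_j)\mapsto(r_jt_j,rr_j\mathbf z_j)$. It normalizes $U$, so $\Q[V]^U$ is graded by $\Z^{k+2}$.

\begin{lem}\label{lem:nagata}
The component of $\Q[V]^U$ of degree $(D,m_0,\dots,m_k)$ is isomorphic to $\mathcal R(D,m_0,\dots,m_k)$.
\end{lem}

\begin{proof}
After inverting the $t_j$, the group $U$ acts by translations on the vectors $\mathbf z_j/t_j$. So the invariants of the localized ring are the polynomials in $t_j^{\pm1}$ and in the coordinates of $\sum_j\mathbf z_j/t_j$. Those of the given degree are
\[
H\Bigl(\sum_j\mathbf z_j/t_j\Bigr)\prod_jt_j^{m_j},
\]
where $H$ is a form of degree $D$. This is a polynomial if and only if, for each $j$, the degree of $H(\zeta_0+\dots+\zeta_k)$ in $\zeta_j\in Z_j$ is at most $m_j$. Since $Z_0$ is the whole space, that degree is $\deg_{Z_j}H$.
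\end{proof}

The pieces can now be assembled.

\begin{thm}\label{thm:main}
There are a rational vector space $V$, a commutative unipotent group $U\subseteq\mathrm{GL}(V)$, and a computable sequence of split tori $T_N\subseteq\mathrm{GL}(V)$ of constant dimension that normalize $U$, such that the set
\[
\{N\in\N\mid\Q[V]^{T_NU}\ne\Q\}
\]
is $\Sigma_1$-complete.
\end{thm}

\begin{proof}
The systems $S,S'$, and hence $V$, $U$ and $\TT$, do not depend on $N$. The vectors $\Theta(\varepsilon(Y),E(Y))$, for rational $Y$, form a four-dimensional subspace of $\Q^{k+2}$ that can be computed from $N$. Let $T_N$ be the subtorus of $\TT$ whose Lie algebra annihilates this subspace and has codimension four. The invariants of $T_NU$ are the sum of the components of $\Q[V]^U$ with degree in the subspace. By \eqref{eq:tensor} and Lemmas~\ref{lem:linear} and~\ref{lem:nagata},
\[
\Q[V]^{T_NU}\cong\bigoplus_{Y\in\MM}B_{e(Y)}\otimes B'_{e'(C^{-1}Y\kappa)}
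\]
as vector spaces. The summand for $Y=0$ is $\Q$. Another summand is non-zero exactly if $Y$ is a witness. By Propositions~\ref{prop:halt} and~\ref{prop:nonhalt}, a witness exists if and only if the machine halts on $N$.
\end{proof}

We can now return to the three tasks of the introduction.

\begin{cor}
For connected solvable linear groups $G$ there is
\begin{enumerate}
\item no computable bound for the least degree of a non-constant invariant, when there is one;
\item no procedure that returns a finite set of generators of $\Q[V]^G$ whenever one exists and never returns a wrong answer;
\item no algorithm that finds a quasi-affine variety whose ring of functions is $\Q[V]^G$.
\end{enumerate}
\end{cor}

\begin{proof}
The invariants of a given degree can be found by linear algebra. So a bound as in (1) would decide whether $\Q[V]^G=\Q$. A procedure as in (2), run in parallel with a search for a non-constant invariant, would decide the same question. So would an algorithm as in (3), because a quasi-affine variety has the ring of functions $\Q$ only if it is a single rational point.
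\end{proof}

For the remaining task we use a published example. Totaro \cite{Tot08} gives a linear action of $G'=\mathbb G_a^3$ on a rational vector space $V'$ whose ring of invariants is not finitely generated.

\begin{thm}\label{thm:fg}
It is undecidable whether the ring of invariants of a linear algebraic group is finitely generated. This holds for semidirect products of a torus and a vector group acting on a fixed space.
\end{thm}

\begin{proof}
Let $A=\Q[V]^{T_NU}$ and $A'=\Q[V']^{G'}$, graded by total degree. Let $\mathbb G_m$ act on $V\oplus V'$ with the weights $1$ and $-1$. The ring of invariants of $T_NU\times G'\times\mathbb G_m$ is $A''=\bigoplus_jA_j\otimes A'_j$. If $A=\Q$, then $A''=\Q$ is finitely generated.

Suppose that $A\ne\Q$ and that $A''$ is finitely generated. The set $\Sigma=\{j\mid A_j\ne0\}$ is a non-zero submonoid of $\N$, so it has finitely many generators. For each of them choose a non-zero element of $A$ of that degree, and choose a rational point of $V$ at which none of these elements vanishes. Evaluation at this point maps $A''$ onto $A^*=\bigoplus_{j\in\Sigma}A'_j$, which is therefore finitely generated. Every homogeneous element of $A'$ has a power in $A^*$. Hence $A'$ is integral over $A^*$. Its field of fractions, being a subfield of $\Q(V')$, is then a finite extension of that of $A^*$. By the finiteness of integral closure $A'$ is a finite $A^*$-module, contrary to the choice of $G'$.

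So $A''$ is finitely generated if and only if $A=\Q$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{First Integrals: A Case Study}\label{sec:case}

Poincar\'e \cite{Poi91} asked how to recognize whether a polynomial differential equation in the plane is algebraically integrable. In any dimension one may ask whether a polynomial vector field $\mathcal D$ has a first integral, that is, a non-constant solution of $\mathcal Df=0$. Special classes of vector fields are understood, see \cite{Gra26} for a recent example. Undecidability has lately been established for stability questions \cite{Kor26,SLL26}. Theorem~\ref{thm:main} settles the question of polynomial first integrals in high dimension.

\begin{cor}
There are numbers $n$ and $r$ for which it is undecidable whether a vector field on $\Q^n$, with polynomial coefficients of degree at most $r+1$, has a non-constant polynomial first integral.
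\end{cor}

\begin{proof}
Let $\mathcal D_1,\dots,\mathcal D_r$ be the linear vector fields on $V$ given by a basis of the Lie algebra of $T_NU$. The group is connected, so their common polynomial first integrals are its invariants. With a new variable $u$ put
\[
\mathcal D=u^{r+1}\frac{\partial}{\partial u}+\sum_{i=1}^ru^{i-1}\mathcal D_i .
\]
If $f$ has degree $j\ge1$ in $u$, then the first summand of $\mathcal Df$ has degree $j+r$ in $u$, and the others have smaller degree. So $\mathcal Df=0$ implies that $f$ does not depend on $u$. Comparing the powers of $u$ then gives $\mathcal D_if=0$ for all $i$. Hence the kernel of $\mathcal D$ is $\Q[V]^{T_NU}$.
\end{proof}

There is a discrete counterpart. Consider a loop that executes, in each iteration, one of finitely many invertible linear assignments. For a given initial state, all polynomial equations that hold throughout the loop can be computed \cite{HOPW18}. Conserved quantities, which have to work for all initial states at once, behave differently.

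\begin{cor}
It is undecidable whether finitely many invertible rational matrices $A_1,\dots,A_r$ admit a non-constant polynomial $f$ with $f(A_ix)=f(x)$ for all $i$ and $x$.
\end{cor}

\begin{proof}
Take a basis of the vector group $U$ and the values at $2$ of a basis of the one-parameter subgroups of $T_N$. These matrices generate a Zariski dense subgroup of $T_NU$, which has the same invariants.
\end{proof}

\section{Conclusion}

We have used a cycle of divisibilities to construct algebras whose non-zero degrees are described by a reflection group, and we have shown that linear conditions on these degrees express the halting problem. As a consequence, the existence of invariants, their finite generation and the existence of polynomial first integrals are all undecidable.

The torus is essential to our argument, and the dimensions are very large. Three questions therefore remain. We do not know whether finite generation is decidable for unipotent groups. We do not know the least dimension in which Theorem~\ref{thm:main} holds. Finally, our method says nothing about rational first integrals, and in particular it leaves Poincar\'e's question for the plane open.

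\end{document}
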